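\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{uthm}{Theorem}
\newtheorem*{ucor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\acts}{\curvearrowright}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\cp}{cp}
\DeclareMathOperator{\lead}{lead}

\title{Measure free factors of locally indicable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the measure free factors of every countable virtually locally indicable group $G$. They are the subgroups that arise as the common zero set of a family of cocycles $G\to\ell^2(G)$. No finiteness condition is imposed on the group or on the subgroup. The condition is necessary in any countable group, and we construct a finitely generated group in which it is not sufficient.
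\end{abstract}

\maketitle

\section{Introduction}

A subgroup $H$ of a countable group $G$ is a {\em measure free factor} if, for some free probability measure preserving action of $G$, the orbit relation of $H$ is a free factor of the orbit relation of $G$. D. Gaboriau \cite{gab-mff} defined this notion in order to build groups that are measure equivalent to free groups, and M. Bridson, M. Tweedale and H. Wilton \cite{btw} applied it to elementarily free groups. Gaboriau proved that $[a_1,b_1]\cdots[a_g,b_g]$ generates a measure free factor of $F_{2g}$ and that a proper power never generates one. He asked which elements of a free group do.

J. Alonso \cite{alonso} found further families, among them the words $a^kb^n$ and $xy_1x^{m_1}y_1^{-1}\cdots y_kx^{m_k}y_k^{-1}$, together with examples in virtually free groups. C. Conley, D. Gaboriau, A. Marks and R. Tucker-Drob \cite{cgmt} generalized results of Alonso by means of one-ended spanning forests. The analogue of Gaboriau's question for free group factors was recently settled by D. Shlyakhtenko \cite{shl} and by \L. Grabowski and M. Wirth \cite{gw}.

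Here we replace these families of examples by a necessary and sufficient condition, which applies to arbitrary subgroups of a much larger class of groups. Say that $H\leq G$ is {\em $L^2$-closed} if for every $g\in G\setminus H$ there is a cocycle $b:G\to\ell^2(G)$ with $b|_H=0$ and $b(g)\neq0$. A group is {\em locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. The virtually locally indicable groups include the virtually free groups, surface groups, limit groups, free-by-cyclic groups, torsion-free one-relator groups and virtually special groups.

\begin{uthm}{\rm\bf\ref{main}} Let $G$ be a countable virtually locally indicable group. A subgroup of $G$ is a measure free factor if and only if it is $L^2$-closed.
\end{uthm}

In a torsion-free group, the zero set of a cocycle $G\to\Q G$ is an ordinary free factor, by the almost stability theorem of W. Dicks and M. Dunwoody \cite{dd}. Theorem \ref{main} says that passing from $\Q G$ to $\ell^2(G)$ amounts to passing from free factors to measure free factors. It implies that in these groups any intersection of measure free factors is a measure free factor. It also has a numerical form, in terms of the first $L^2$-Betti number $\beta_1$.

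\begin{ucor}{\rm\bf\ref{betti}} Let $G$ be countable and virtually locally indicable, and let $H\leq G$ be infinite with $\beta_1(H)<\infty$. Then $H$ is a measure free factor of $G$ if and only if $\beta_1(L)>\beta_1(H)$ whenever $H\lneq L\leq G$.
\end{ucor}

In particular, an element of infinite order in a virtually free group generates a measure free factor exactly when it generates a maximal virtually cyclic subgroup (Corollary \ref{amenable}). In a free group this means that it is not a proper power, which answers Gaboriau's question. For finitely generated subgroups of free groups, the link between $L^2$-conditions and the ranks of overgroups is due to A. Jaikin-Zapirain \cite{jaikin}, from whom we borrow the term $L^2$-closed.

Measure free factors are $L^2$-closed in every countable group (Proposition \ref{necessary}), so it is natural to expect Theorem \ref{main} to hold with no hypothesis on $G$. This turns out to be false.

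\begin{uthm}{\rm\bf\ref{example}} There is a countable, locally virtually free group with an $L^2$-closed abelian subgroup that is not a measure free factor. There is also a finitely generated group with a finitely generated $L^2$-closed subgroup that is not a measure free factor.
\end{uthm}

These examples rely on finite subgroups of unbounded order. We do not know whether Theorem \ref{main} extends to all torsion-free groups, or to all finitely presented groups.

Section \ref{sec:prelim} collects the definitions and the results that we quote. The two main tools come next. In section \ref{sec:cuts} we characterize the measure free factors of any countable group by the existence of cuts of bounded capacity (Theorem \ref{cuts}). In section \ref{sec:series} we show that finitely many rational series over a locally indicable group can be made finitely supported away from a sparse random set (Theorem \ref{truncate}). Section \ref{sec:main} combines the two to prove Theorem \ref{main} and its corollaries, and section \ref{sec:example} proves Theorem \ref{example}.

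\section{Preliminaries}\label{sec:prelim}

All groups are countable, and p.m.p. stands for probability measure preserving.

\subsection{Measure free factors and random trees}\label{sec:mff}

Let $F,S\subset E$ be p.m.p. Borel equivalence relations with countable classes. The {\em incidence graph} of an $E$-class $C$ has a vertex for each $F$-class and for each $S$-class in $C$. Each point of $C$ gives an edge, which joins its two classes. We write $E=F*S$ if almost every incidence graph is a tree. This is equivalent to the usual definition by alternating cycles. We denote by $E_G^X$ the orbit relation of an action $G\acts X$.

\begin{definition}\cite{gab-mff} A subgroup $H\leq G$ is a {\em measure free factor} if $E_G^X=E_H^X*S$ for some free p.m.p. action $G\acts X$ and some Borel equivalence relation $S$.
\end{definition}

Given $\xi\in X$, we identify $G$ with the orbit of $\xi$ by $g\mapsto g^{-1}\xi$, so that the $E_H^X$-classes become the left cosets of $H$. A Borel structure on the orbits then becomes an {\em invariant random} structure on $G$, that is, one whose law is invariant under left translations. Conversely, every invariant random structure comes from a free p.m.p. action, namely the product of its law with a Bernoulli shift.

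If $H$ is a measure free factor, the incidence graph is thus an invariant random tree $\T$ with edge set $G$, which has the cosets $xH$ among its vertices. Orient each edge $z$ away from $zH$, and let $\gamma(x,y)\in\ell^2(G)$ be the signed indicator function of the path from $xH$ to $yH$. It has finite support, it vanishes exactly when $xH=yH$, and $\gamma(x,y)+\gamma(y,z)=\gamma(x,z)$.

\begin{lemma}\label{transitive} If $H$ is a measure free factor of $K$, and $K$ is a measure free factor of $G$, then $H$ is a measure free factor of $G$.
\end{lemma}

\begin{proof}
Let $K\acts X$ and $G\acts Y$ witness the hypotheses. Let $Z$ be the product of $Y$ with the action of $G$ coinduced from $X$ (see \cite[Section 2.3]{alonso}). It maps $K$-equivariantly to $X$ and $G$-equivariantly to $Y$. Such maps are bijective on orbits, so both splittings pull back to $Z$. We get $E_G^Z=E_K^Z*S=E_H^Z*(S'*S)$.
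\end{proof}

\subsection{Cocycles and $L^2$-Betti numbers}

A {\em cocycle} is a map $b$ from $G$ to a left $G$-module with $b(gh)=b(g)+gb(h)$. Its zero set is a subgroup.

\begin{definition} The {\em $L^2$-closure} of $H$ in $G$ is the common zero set of all the cocycles $G\to\ell^2(G)$ that vanish on $H$.
\end{definition}

This is the smallest $L^2$-closed subgroup containing $H$. Let $\U(G)\supset\ell^2(G)$ be the algebra of operators affiliated with the von Neumann algebra of $G$. The following facts are needed only for the corollaries.

\begin{enumerate}
\item[(B1)] For a free p.m.p. action, $\beta_i(E_G^X)=\beta_i(G)$. For a p.m.p. relation $S$, the number $\beta_0(S)$ is the integral of $1/|[\xi]_S|$ \cite{gab-l2}.
\item[(B2)] The quantity $\beta_1-\beta_0+1$ is additive under free products of p.m.p. relations \cite{ag}.
\item[(B3)] If $H\leq K$, then $\beta_1(H)$ is the von Neumann dimension of $H^1(H,\U(K))$ \cite{pt}.
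\item[(B4)] A group is {\em treeable} if the orbit relation of one of its free p.m.p. actions is generated by an acyclic Borel graph. This property passes to subgroups \cite{gab-cout}. A treeable group has $\beta_1=0$ if and only if it is amenable \cite{gab-l2}.
\end{enumerate}

\subsection{Locally indicable groups}\label{sec:li}

Let $\Gamma$ be locally indicable. By a theorem of S. Brodskii it has a {\em Conradian} left-invariant order, which we fix (see \cite[Section 2]{grater}). The convex subgroups of $\Gamma$ are linearly ordered by inclusion. A {\em jump} is a pair $N\lneq K$ of convex subgroups with no other between them. For each jump there is an order preserving homomorphism $\varphi:K\to\R$ with kernel $N$. Every finite set containing a non-trivial element lies in $K$ but not in $N$, for some jump $(N,K)$.

Let $\Q((\Gamma))$ be the space of {\em series}, meaning functions $\Gamma\to\Q$ with well-ordered support. It is a left $\Q\Gamma$-module. We will use the following combination of results of A. Jaikin-Zapirain and D. L\'opez-\'Alvarez and of J. Gr\"ater.

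\begin{theorem}\label{field}\cite{jl}, \cite[Theorem 8.1]{grater} The division closure $D$ of $\Q\Gamma$ in $\U(\Gamma)$ is a division ring, and the action of $\Q\Gamma$ on $\Q((\Gamma))$ extends to a left $D$-module structure.
\end{theorem}

The map $a\mapsto a\cdot1$ embeds $D$ in $\Q((\Gamma))$. So each $a\in D$ has coefficients $a(g)$ and a support, and $(xa)(y)=a(x^{-1}y)$ for $x,y\in\Gamma$. For $a\neq0$ put $\lead(a)=\min\supp a$.

For a subgroup $L\leq\Gamma$, let $D_L$ be the division subring generated by $\Q L$. If $Y\subset\Gamma$ satisfies $LY=Y$, then restriction of series to $Y$ commutes with $\Q L$, and therefore with $D_L$. In particular, the elements of $D_L$ are supported in $L$.

Fix a jump $(N,K)$, and call $\varphi(k)$ the {\em degree} of $k\in K$. The elements of $kD_N$ are {\em homogeneous} of degree $\varphi(k)$. They send series supported in $\varphi^{-1}(J)$ to series supported in $\varphi^{-1}(J+\varphi(k))$, for any $J\subset\R$. Finite sums of homogeneous elements will be called {\em polynomials}. They form a crossed product of $D_N$ with the torsion-free abelian group $K/N$. This is an Ore domain, and $D_K$ is its ring of fractions. Hence any finitely many $a\in D_K$ can be written with a common denominator,
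\begin{equation}\label{ore}
a=p_aq^{-1},\qquad q=1-r,
\end{equation}
where $p_a$ and $r$ are polynomials and $r$ involves only positive degrees.

Expanding $q^{-1}=\sum r^j$ embeds $D_K$ in the ring of formal sums $\sum_{\ell\in\R}a_\ell$, where $a_\ell$ is homogeneous of degree $\ell$ and there are finitely many non-zero terms below each degree. We call $a_\ell$ the {\em components} of $a$.

The operator $q$ preserves the lowest degree occurring in a series supported in $K$, and hence so does $q^{-1}$. Thus an element of $D_K$ with no components below degree $\ell$ raises that lowest degree by at least $\ell$. Applying this to the tails of $\sum a_\ell$ shows that, as a series, $a_\ell$ is the restriction of $a$ to $\varphi^{-1}(\ell)$.

\section{Splitting along cuts}\label{sec:cuts}

In this section $G$ is any countable group and $H\leq G$. The argument is in the tradition of Stallings' theorem. Nested minimal cuts go back to R. Gomory and T. Hu \cite{gh}, and the tree they define is Dunwoody's structure tree \cite{dd}. For finite cuts in Borel graphs, free product decompositions were obtained by A. Tserunyan \cite{tserunyan}. Our cuts have infinite boundary, but its total weight is finite.

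\begin{definition} A {\em weight} on $G$ is a symmetric function $\rho$, from pairs of distinct elements of $G$ to $(0,\infty)$. An {\em $H$-cut} is a set $A\subset G$ with $AH=A$. Its {\em boundary} $\partial A$ is the set of unordered pairs that it separates, and its {\em capacity} $\capa(A)$ is the total weight of $\partial A$.
\end{definition}

\begin{theorem}\label{cuts} The subgroup $H$ is a measure free factor of $G$ if and only if there is an invariant random weight on $G$ for which, almost surely, any two distinct cosets of $H$ are separated by an $H$-cut of capacity at most $1$.
\end{theorem}

First fix a single weight with this separation property. The $H$-cuts form a compact space under pointwise convergence, and $\capa$ is lower semicontinuous on it. So for $xH\neq yH$, the $H$-cuts separating $x$ from $y$ have a least capacity $\kappa(x,y)$, and $\rho(x,y)\leq\kappa(x,y)\leq1$. We call a cut attaining it {\em tight} for $\{x,y\}$. Put $\kappa(x,y)=\infty$ if $xH=yH$.

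A cut separating $x$ from $z$ separates $y$ from one of them. Hence, for each $\delta>0$, the condition $\kappa(x,y)>\delta$ defines an equivalence relation $x\sim_\delta y$.

\begin{lemma}\label{nested} Any two tight cuts $A,B$ are nested: one of the four corners $A\cap B$, $A\setminus B$, $G\setminus(A\cup B)$, $B\setminus A$ is empty.
\end{lemma}

\begin{proof}
Let $A$ be tight for $\{x,y\}$ and $B$ for $\{u,v\}$, and suppose that no corner is empty. Two corners are {\em opposite} if they lie on different sides of both $A$ and $B$. If $Z,Z'$ are opposite, then
\begin{equation}\label{submod}
\capa(Z)+\capa(Z')<\capa(A)+\capa(B),
\end{equation}
because the difference is twice the weight of the pairs joining the other two corners.

A corner meeting $\{x,y\}$ separates $x$ from $y$, so its capacity is at least $\capa(A)$. Likewise a corner meeting $\{u,v\}$ has capacity at least $\capa(B)$. By \eqref{submod}, a corner of the first kind is never opposite to one of the second kind.

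If $x$ and $y$ were on the same side of $B$, then one of $u,v$ would be on the other side, in a corner opposite to that of $x$ or that of $y$. So $B$ separates $x$ from $y$. Symmetrically, $A$ separates $u$ from $v$. It follows that $\capa(A)=\capa(B)$, and now the opposite corners containing $x$ and $y$ contradict \eqref{submod}.
\end{proof}

In particular, the tight cuts for $\{x,y\}$ that contain $x$ form a chain. They also form a closed set, so there is a smallest one, which we denote by $A(x,y)$.

\begin{lemma}\label{finite} Let $C$ be a class of $\sim_{\delta/2}$, and let $u,v\in C$. As $A$ ranges over the $H$-cuts with $\capa(A)\leq\delta$, $u\in A$ and $v\notin A$, the set $A\cap C$ takes finitely many values.
\end{lemma}

\begin{proof}
These cuts form a compact metrizable space, so it suffices to show that $A\mapsto A\cap C$ is locally constant. Let $A_i\to A$ in this space. Since $\partial(A_i\triangle A)=\partial A_i\triangle\partial A$, we have
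\[ \capa(A_i\triangle A)=\capa(A_i)+\capa(A)-2\rho(\partial A_i\cap\partial A). \]
Now $\rho(\partial A_i\cap\partial A)\to\capa(A)$, and $\capa(A)>\delta/2$ because $A$ separates two points of $C$. Therefore $\capa(A_i\triangle A)<\delta/2$ for large $i$. Then $A_i\triangle A$ separates no two points of $C$. As it does not contain $u$, it is disjoint from $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cuts}]
Suppose that the random weight exists, and realize it on a free p.m.p. action $G\acts X$. The least capacity of an $H$-cut that contains one given finite set and avoids another is lower semicontinuous in $\rho$. So $\kappa(x,y)$ and $A(x,y)$ are Borel functions of $\rho$. The relations $\sim_{2^{-n}}$ thus define Borel equivalence relations $E_0\subset E_1\subset\cdots$ on $X$, with $E_0=E_H^X$ and $\bigcup E_n=E_G^X$. It is enough to find Borel relations $S_n$ with $E_{n+1}=E_n*S_n$, for then $E_G^X=E_H^X*(S_0*S_1*\cdots)$.

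Let $C$ be an $E_{n+1}$-class. Consider the partitions of $C$ into two parts given by the cuts $A(x,y)$, for $x,y\in C$ with $\kappa(x,y)\leq2^{-n}$. By Lemmas \ref{nested} and \ref{finite} they are nested, and finitely many of them separate any two points. So they are the edges of a tree $T_C$ \cite[Section II.1]{dd}. There is a map $\pi$ from $C$ to the vertices of $T_C$, under which each edge induces the corresponding partition. The non-empty fibers of $\pi$ are the $E_n$-classes in $C$.

Call the vertices in $\pi(C)$ {\em occupied}. Call the components of their complement in the topological tree $T_C$ {\em regions}. A {\em flag} is a pair $f=(o,e)$, where $o$ is an occupied endpoint of the edge $e$. Regard $f$ as joining $o$ to the region that contains the interior of $e$. In this way the flags are the edges of a tree $T'_C$, whose vertices are the regions and the occupied vertices.

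For each flag $f=(o,e)$ we choose a point $p(f)\in\pi^{-1}(o)$, as follows. The pairs in $C$ separated by $e$ have positive weights with finite sum, so the largest of these weights is attained by finitely many pairs. Among the points in those pairs, let $\xi$ be the least in a fixed Borel linear order on $X$. Let $p(f)=g\xi$, where $g$ is the first element, in a fixed enumeration of $G$, with $g\xi\in\pi^{-1}(o)$.

Let $S_n$ be generated by the pairs $(p(f),p(f'))$, where $f$ and $f'$ are flags at the same region. It is Borel, since it is defined from $\rho$ and the sets $A(x,y)$ by quantifying over countable classes.

Finally, in $T'_C$ replace each occupied vertex $o$ by a star with center $o$ and leaves $\pi^{-1}(o)$, and attach each flag $f$ at the leaf $p(f)$. The result is a tree. Contracting all its flags gives the incidence graph of $E_n$ and $S_n$ on $C$, which is therefore a tree too. So $E_{n+1}=E_n*S_n$.

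Conversely, let $H$ be a measure free factor, with random tree $\T$. Fix a positive function $\alpha$ on $G$ with sum $1$. For $xH\neq yH$, let $\rho(x,y)$ be the minimum of $\alpha(z^{-1}x)\alpha(z^{-1}y)$ over $z\in\supp\gamma(x,y)$. Give weight $1$ to all other pairs. Then the $H$-cut defined by any edge $z$ of $\T$ has capacity at most $1$.
\end{proof}

\section{Truncating series}\label{sec:series}

Throughout this section $\Gamma$ is locally indicable, and we keep the notation of subsection \ref{sec:li}. We argue by induction on the complexity of elements of $D$, a method due to I. Hughes \cite{hughes} and developed by N. Dubrovin and in \cite{dhs}. The next two lemmas are versions of results of Dubrovin and Gr\"ater (see \cite{grater}). We prove them in the form that we need.

\begin{lemma}\label{complexity} There is an ordinal valued function $\cp$ on $D$, invariant under left multiplication by $\Gamma$, with the following property. Every non-zero $a\in D$ has a left translate $a'$ such that either $a'\in\Q$, or $a'\in D_K$ for some jump $(N,K)$ and all the components of $a'$ satisfy $\cp(a'_\ell)<\cp(a)$.
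\end{lemma}

\begin{proof}
Let $\oplus$ and $\otimes$ be the natural sum and product of ordinals. Recall that the ordinals below $\omega^\alpha$ are closed under $\oplus$, and those below $\omega^{\omega^\alpha}$ are closed under both operations.

An {\em expression} is a formal sum $s=t_1+\dots+t_m$, $m\geq1$, of {\em terms} $t=\lambda g\,s_1^{-1}\cdots s_k^{-1}$. Here $\lambda\in\Q^\times$, $g\in\Gamma$, $k\geq0$, and the {\em inner} expressions $s_i$ have been formed earlier and have non-zero value in $D$. Define sizes recursively by
\[ |s|=|t_1|\oplus\dots\oplus|t_m|,\qquad |t|=\omega^{\omega^{|s_1|}}\otimes\dots\otimes\omega^{\omega^{|s_k|}}. \]
Thus $|t|$ is a power of $\omega$, equal to $1$ if $k=0$.

Conjugating all the group elements in an expression conjugates its value and preserves its size. This lets us move group elements to the left in any product, so every element of $D$ is the value of an expression. For $a\neq0$ let $\cp(a)$ be the least size of such an expression, and put $\cp(0)=0$. Then $\cp(ga)=\cp(a)$ for $g\in\Gamma$, and
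\[ \cp(a+b)\leq\cp(a)\oplus\cp(b),\quad \cp(ab)\leq\cp(a)\otimes\cp(b),\quad \cp(a^{-1})\leq\omega^{\omega^{\cp(a)}}. \]

Call an expression {\em normalized} if its first term has $g=1$ and all its inner expressions are normalized. This is preserved by conjugation. Normalizing from the inside out, and moving group elements to the left, we see that some left translate $a'$ of $a$ has a normalized expression of size $\cp(a)$.

Say that an expression is {\em over} $L$ if all the group elements occurring in it, at any depth, lie in $L$. If the expression for $a'$ is over $\{1\}$, then $a'\in\Q$. Otherwise it is over $K$ but not over $N$, for some jump $(N,K)$. We finish by showing, by induction on depth, that if $s$ is normalized, over $K$ and not over $N$, then all the components of its value have $\cp<|s|$.

Let $s_i$ be an inner expression of $s$, with value $b$. If $s_i$ is over $N$, then $b^{-1}\in D_N$ and $\cp(b^{-1})\leq\omega^{\omega^{|s_i|}}$. If not, the components of $b$ have $\cp<|s_i|$ by induction. Each component of $b^{-1}$ is a finite signed sum of products of these components and of the inverse of the lowest one. So it has $\cp<\omega^{\omega^{|s_i|}}$.

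Consequently, if a term $t$ of $s$ has an inner expression that is not over $N$, then all its components have $\cp<|t|$. Any other term is homogeneous of degree $\varphi(g)$, and has $\cp\leq|t|$. If $s$ has a term of the first kind, the claim follows by adding up. If it has none, then its first term has degree $0$ and some other term does not. Each component is then the sum of a proper subset of the terms, and again $\cp<|s|$.
\end{proof}

\begin{lemma}\label{leading} Let $0\neq a\in D$. If a series $m$ is supported in $\{g:g>1\}$, then $am$ is supported in $\{g:g>\lead(a)\}$.
\end{lemma}

\begin{proof}
The statement is invariant under left translation of $a$, and it is clear for $a\in\Q$. By Lemma \ref{complexity} and induction on $\cp(a)$, we may assume that $a\in D_K$ and that the statement holds for its lowest component $a_\ell$. Note that $\lead(a)=\lead(a_\ell)$.

Write $m=m_0+m_1+m_2$, with the summands supported in $N$, $K\setminus N$ and $\Gamma\setminus K$. The set of elements larger than all of $K$ is invariant under left multiplication by $K$. It supports $m_2$, so it supports $am_2$. The series $am_1$ and $(a-a_\ell)m_0$ are supported in degrees greater than $\ell$. The remaining part is $a_\ell m_0$, to which the induction hypothesis applies.
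\end{proof}

Call $\theta\in D$ {\em unipotent} if $\theta-1$ is supported in $\{g:g>1\}$. By Lemma \ref{leading}, $a\theta$ then has the same leading term as $a$, for every $a\neq0$. In particular, products of unipotent elements are unipotent.

The proof of the next theorem uses independent random heights on the cosets of convex subgroups. A. Poulin and K. Wr\'obel \cite{pw} used Conradian orders and heights of this kind to compute the cost of one-relator groups.

\begin{theorem}\label{truncate} Let $P\subset D\setminus\{0\}$ be finite and let $\varepsilon>0$. There are a finite set $B\subset\Gamma$, a finite set $\Theta$ of unipotent elements, and an invariant random set $W\subset\Gamma$ with $\PP(1\in W)\leq\varepsilon$, such that the following holds almost surely. For every $y\in\Gamma$ there is $\theta\in\Theta$ with
\begin{equation}\label{trunc}
\supp(a\theta)\subset(B\cap\supp a)\cup W^{-1}y\qquad\mbox{for all }a\in P.
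\end{equation}
\end{theorem}

\begin{proof}
We prove in addition that if $L$ is a convex subgroup with $P\subset\Gamma D_L$, then one can take $\Theta\subset D_L$. We use induction on the ordinal $\bigoplus_{a\in P}\omega^{\cp(a)}$.

The elements of $P$ may be translated on the left, independently of one another. Indeed, if $B,\Theta,W$ work for $\{g_a^{-1}a:a\in P\}$ and $\varepsilon/|P|$, then $\bigcup g_aB$, $\Theta$ and $\bigcup Wg_a^{-1}$ work for $P$ and $\varepsilon$. So we replace each $a$ by the translate given by Lemma \ref{complexity}. If $P\subset\Q$, take $B=\Theta=\{1\}$ and $W=\emptyset$.

Otherwise let $(N,K)$ be the largest of the jumps that occur. Then $P\subset D_K$, and each $a\in P$ either lies in $D_N$ or has all its components of smaller complexity. At least one $a$ is of the second kind. It has at least two non-zero components, so its support meets two cosets of $N$. Since its support lies in one left coset of $L$, we get $K\leq L$.

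Write $a=p_aq^{-1}$ for $a\in P$, as in \eqref{ore}. Choose $R>0$ so that all the $p_a$ have their degrees in $[-R,R]$, and choose $M\geq4R/\varepsilon$. For $t\in[0,M)$ put
\[ \theta_t=q\sum_{\ell\leq t}(q^{-1})_\ell\in D_K. \]
These elements form a finite set. They are unipotent, because $1-\theta_t$ has components only in degrees greater than $t$. From $a\theta_t=p_a\sum_{\ell\leq t}(q^{-1})_\ell$ we get
\begin{equation}\label{window}
(a\theta_t)_\ell=a_\ell\ \mbox{ if }\ell\leq t-R,\qquad (a\theta_t)_\ell=0\ \mbox{ if }\ell>t+R.
\end{equation}

Let $P'$ be the finite set of non-zero components of degree at most $M$ of the elements of $P$. Its ordinal is smaller than that of $P$, and $P'\subset\Gamma D_N$. By induction we obtain $B$, $\Theta'\subset D_N$ and $W'$ for $P'$ and $\varepsilon/2$.

Let $\tau:\Gamma\to\R/M\Z$ be a random map with $\tau(xk)=\tau(x)+\varphi(k)$ for $x\in\Gamma$ and $k\in K$. We choose it uniformly on each left coset of $K$, independently for different cosets and independently of $W'$. Its law is invariant. Put
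\[ W=W'\cup\tau^{-1}([-R,R]),\qquad \Theta=\{\theta_t\theta':t\in[0,M),\ \theta'\in\Theta'\}. \]
Then $\PP(1\in W)\leq\varepsilon$ and $\Theta\subset D_K\subset D_L$.

Given $y$, let $t\in[0,M)$ represent $\tau(y)$. Let $\theta'\in\Theta'$ be the element provided for $y$ by the induction, and put $\theta=\theta_t\theta'$. As $\theta'$ is homogeneous of degree $0$, the components of $a\theta$ are $(a\theta_t)_\ell\,\theta'$.

Let $z\in\supp(a\theta)$ have degree $\ell$. By \eqref{window}, $\ell\leq t+R$. If $\ell>t-R$, then $\tau(yz^{-1})=t-\ell\in[-R,R]$, so $z\in W^{-1}y$. If $\ell\leq t-R$, then $a_\ell\in P'$ and
\[ z\in\supp(a_\ell\theta')\subset(B\cap\supp a_\ell)\cup(W')^{-1}y. \]
Since $\supp a_\ell\subset\supp a$, this proves \eqref{trunc}.
\end{proof}

\section{Measure free factors of virtually locally indicable groups}\label{sec:main}

We start with the implication that holds in general. It is a relative form of the theorem of A. Alvarez and D. Gaboriau \cite{ag} that non-amenable groups with $\beta_1=0$ are measurably freely indecomposable.

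\begin{proposition}\label{necessary} In any countable group, every measure free factor is $L^2$-closed.
\end{proposition}

\begin{proof}
Let $H$ be a measure free factor of $G$, let $\gamma$ be as in subsection \ref{sec:mff}, and let $g\notin H$. Choose a vector $\zeta\neq0$ with $\PP(\gamma(1,g)=\zeta)>0$. Enumerate $G=\{g_1,g_2,\ldots\}$ and fix $\varepsilon>0$. Choose finite sets $B_j\subset G$ with $\PP(\supp\gamma(1,g_j)\not\subset B_j)\leq2^{-j}\varepsilon$. Let $Q$ be the random orthogonal projection onto the closed span of those $\gamma(x,xg_j)$ whose support is not contained in $xB_j$.

The bounded equivariant random operators $T$ on $\ell^2(G)$ form the finite von Neumann algebra of the action, with trace $\EE\langle T\delta_1,\delta_1\rangle$. For each $j$, and each of the countably many possible values $\zeta'$ of $\gamma(1,g_j)$, consider the operator that sends $\delta_x$ to $x\zeta'$ if $\gamma(x,xg_j)=x\zeta'$, and to $0$ otherwise. Its range projection has trace at most $\PP(\gamma(1,g_j)=\zeta')$. Now $Q$ is the join of these projections over the pairs $(j,\zeta')$ with $\supp\zeta'\not\subset B_j$, so its trace is at most $\varepsilon$. Hence $\EE\|Q\zeta\|_2^2\leq\varepsilon\|\zeta\|_1^2$. For small $\varepsilon$ we can therefore fix a realization with $\gamma(1,g)=\zeta$ and $\eta=\zeta-Q\zeta\neq0$.

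Put $f(x)=\langle\gamma(1,x),\eta\rangle$. This function is constant on the left cosets of $H$, and $f(g)-f(1)=\|\eta\|_2^2\neq0$. Since $Q\eta=0$, we have
\[ |f(xg_j)-f(x)|=|\langle\gamma(x,xg_j),\eta\rangle|\leq\sum_{z\in B_j}|\eta(xz)|, \]
which is square summable in $x$. So $b(k)(x)=f(x^{-1}k)-f(x^{-1})$ defines a cocycle $b:G\to\ell^2(G)$ that vanishes on $H$ but not at $g$.
\end{proof}

\begin{theorem}\label{main} Let $G$ be a countable virtually locally indicable group. A subgroup of $G$ is a measure free factor if and only if it is $L^2$-closed.
\end{theorem}

\begin{proof}
Let $H\leq G$ be $L^2$-closed. By Proposition \ref{necessary}, it suffices to construct a random weight as in Theorem \ref{cuts}. Let $\Gamma\leq G$ be locally indicable of finite index, with division ring $D$.

{\em Step 1: Coordinates.} Let $I$ be the kernel of the augmentation $\Q[G/H]\to\Q$. In the left $D$-vector space $V=D\otimes_{\Q\Gamma}I$, put $d(x,y)=1\otimes(yH-xH)$.

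We claim that $d(x,y)\neq0$ if $xH\neq yH$. Take a cocycle $b:G\to\ell^2(G)$ with $b|_H=0$ and $b(x^{-1}y)\neq0$. It defines a $G$-map $I\to\ell^2(G)$ by $z'H-zH\mapsto b(z')-b(z)$, which does not kill $yH-xH$. As a $\Gamma$-module, $\ell^2(G)$ embeds in the $D$-vector space $\U(\Gamma)^{[G:\Gamma]}$. The resulting map from $I$ to this space factors through $V$, which proves the claim.

Choose a basis of $V$, and let $d_i(x,y)\in D$ be the coordinates of $d(x,y)$. For each pair, only finitely many of them are non-zero. They satisfy
\[ d_i(x,y)+d_i(y,z)=d_i(x,z),\qquad d_i(gx,gy)=g\,d_i(x,y)\quad(g\in\Gamma). \]
Let $e_1,e_2,\ldots$ represent the $\Gamma$-orbits of ordered pairs of distinct elements of $G$. Each such pair is uniquely of the form $xe_j$ with $x\in\Gamma$. Let $P_n$ be the finite set of non-zero elements $d_i(e_j)$ with $j\leq n$.

{\em Step 2: The weight.} Put $\Sigma_0=\{1\}$. For $n\geq1$, apply Theorem \ref{truncate} to the finite set $P_n\Sigma_{n-1}$ with $\varepsilon=2^{-n}$. This gives $B_n$, $\Theta_n$ and $W_n$, and we may assume that $B_n\neq\emptyset$. Put $\Sigma_n=\Sigma_{n-1}\Theta_n$. Take the random sets $W_n$ to be independent. By the Borel--Cantelli lemma, almost surely each $x\in\Gamma$ lies in finitely many of them.

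Define the {\em level} of $xe_j$ as the least $m\geq j$ such that $x\notin W_n$ for all $n\geq m$. To an ordered pair of level $m$ assign the number
\[ \frac{2^{-m}}{m|B_m|}. \]
Let $\rho(z,z')$ be the smaller of the numbers assigned to $(z,z')$ and $(z',z)$. This is a random weight with $\Gamma$-invariant law.

{\em Step 3: The cuts.} Fix a realization for which all levels are finite and the conclusion of Theorem \ref{truncate} holds for every $n$. Let $uH\neq vH$. Choose $i$ with $d_i(u,v)\neq0$, and put $y=\lead(d_i(u,v))$. Let $\theta_n\in\Theta_n$ be the element provided for $y$, and let $\sigma_n=\theta_1\cdots\theta_n\in\Sigma_n$. Then
\begin{equation}\label{descend}
\supp(a\sigma_n)\subset\big(B_n\cap\supp(a\sigma_{n-1})\big)\cup W_n^{-1}y\qquad\mbox{for all }a\in P_n.
\end{equation}

Define $f_n:G\to\Q$ by $f_n(z)=(d_i(u,z)\sigma_n)(y)$. It is constant on the left cosets of $H$, and $f_n(u)=0$. Also $f_n(v)\neq0$, because $\sigma_n$ is unipotent. Let $A$ be the pointwise limit of a subsequence of the sets $f_n^{-1}(0)$. It is an $H$-cut separating $u$ from $v$.

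Suppose that $A$ separates a pair $(z,z')=xe_j$ of level $m$, and put $a=d_i(e_j)$. For some $n\geq m$ we have
\[ 0\neq f_n(z')-f_n(z)=(a\sigma_n)(x^{-1}y). \]
So $a\in P_m$ and $x^{-1}y\in\supp(a\sigma_n)$. The element $x$ lies in none of $W_m,\ldots,W_n$. Applying \eqref{descend} for $n,n-1,\ldots,m$ in turn, we find that $x^{-1}y\in B_m$. Since also $j\leq m$, the cut $A$ separates at most $m|B_m|$ ordered pairs of level $m$. Therefore $\capa(A)\leq\sum_{m\geq1}2^{-m}=1$.

Finally, average the law of $\rho$ over its finitely many translates by $G/\Gamma$. This makes it $G$-invariant and preserves the separation property, so Theorem \ref{cuts} applies.
\end{proof}

\begin{corollary}\label{betti} Let $G$ be countable and virtually locally indicable, and let $H\leq G$ be infinite with $\beta_1(H)<\infty$. Then $H$ is a measure free factor of $G$ if and only if $\beta_1(L)>\beta_1(H)$ whenever $H\lneq L\leq G$.
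\end{corollary}

\begin{proof}
Theorem \ref{main} applies to every subgroup of $G$. Let $H$ be a measure free factor of $G$, and let $H\lneq L$. As $\ell^2(G)$ is a Hilbert sum of copies of $\ell^2(L)$, the subgroup $H$ is $L^2$-closed in $L$. So $E_L^X=E_H^X*S$ for some free p.m.p. action of $L$. The relation $S$ is non-trivial, so $\beta_0(S)<1$. By (B1) and (B2),
\[ \beta_1(L)=\beta_1(H)+\beta_1(S)+1-\beta_0(S)>\beta_1(H). \]

For the converse, let $K$ be the $L^2$-closure of $H$ in $G$. It suffices to show that $\beta_1(K)\leq\beta_1(H)$, since the hypothesis then forces $K=H$. Let $K'$ be the $L^2$-closure of $H$ in $K$. By Theorem \ref{main} and Lemma \ref{transitive}, $K'$ is a measure free factor of $G$, so it is $L^2$-closed in $G$ and $K'=K$. This means that every cocycle $K\to\ell^2(K)$ vanishing on $H$ is zero.

The same then holds for a cocycle $b:K\to\U(K)$ vanishing on $H$. Indeed, $K$ is countable, so there are projections $p$ of trace arbitrarily close to $1$ such that all the operators $b(k)p$ are bounded. Each cocycle $k\mapsto b(k)p$ is zero, and hence $b=0$. It follows that the restriction map $H^1(K,\U(K))\to H^1(H,\U(K))$ is injective, and (B3) gives $\beta_1(K)\leq\beta_1(H)$.
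\end{proof}

\begin{corollary}\label{amenable} Let $G$ be treeable and virtually locally indicable. An infinite amenable subgroup of $G$ is a measure free factor if and only if it is maximal amenable.
\end{corollary}

\begin{proof}
Combine Corollary \ref{betti} with (B4).
\end{proof}

Virtually free groups are treeable, and their amenable subgroups are virtually cyclic. So this corollary determines all the infinite cyclic measure free factors of the free and virtually free groups considered in \cite{alonso}.

\section{Closed subgroups that are not measure free factors}\label{sec:example}

The following construction is modeled on Dunwoody's inaccessible group \cite{dunwoody}.

\begin{theorem}\label{example} There is a countable, locally virtually free group with an $L^2$-closed abelian subgroup that is not a measure free factor. There is also a finitely generated group with a finitely generated $L^2$-closed subgroup that is not a measure free factor.
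\end{theorem}

\begin{proof}
For $n\geq1$ let $A_n$ be cyclic of order $2^n$. The base group of the wreath product $A_{n+1}\wr A_n$ is the direct product of the conjugates $iA_{n+1}i^{-1}$, for $i\in A_n$. Let $C_n$ be the product of those with $i\neq1$. Put
\[ H_n=C_1\times\dots\times C_{n-1},\qquad K_n=H_n\times A_n,\qquad L_n=H_n\times(A_{n+1}\wr A_n). \]
The finite group $L_n$ contains both $K_n$ and $K_{n+1}=H_n\times C_n\times A_{n+1}$, and they intersect in $H_n$. Let
\[ G=L_1*_{K_2}L_2*_{K_3}L_3*_{K_4}\cdots,\qquad H=\bigcup_nH_n. \]
Then $G$ is locally virtually free and $H$ is abelian.

{\em The subgroup $H$ is $L^2$-closed.} Write $G=G_{\leq n}*_{K_{n+1}}G_{>n}$, where the two factors are generated by the $L_k$ with $k\leq n$ and with $k>n$. In the Bass--Serre tree, take the vertex fixed by $G_{>n}$, and assign to $g$ the signed path from this vertex to its translate by $g$. This is a cocycle with values in $\ell^2(G/K_{n+1})\subset\ell^2(G)$, and its zero set is $G_{>n}\supset H$. An element of $G_{\leq n}$ lying in $G_{>n+1}$ belongs to $K_{n+1}\cap K_{n+2}=H_{n+1}$. So $\bigcap_nG_{>n}=H$, as required. Note also that $A_n\cap H\subset A_n\cap K_{n+1}=\{1\}$.

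{\em An inequality for random partitions.} Consider any invariant random partition of $G/H$. Let $q_n$ be the probability that $iH$ and $jH$ are in the same block, averaged over distinct $i,j\in A_n$. We claim that
\begin{equation}\label{half}
q_1\leq q_n+\tfrac12\qquad\mbox{for all }n.
\end{equation}

For distinct $i,j\in A_n$ and any $b,b'\in A_{n+1}$, the element $(ibi^{-1})(jb'j^{-1})$ takes $(iH,jH)$ to $(ibH,jb'H)$, because $C_n\subset H$. Given the partition, let $\mu_i$ be the distribution of the block of $ibH$, for $b$ uniform in $A_{n+1}$. By invariance, the probability that $iH$ and $jH$ share a block equals
\[ \EE\langle\mu_i,\mu_j\rangle\leq\tfrac12\,\EE\big(\|\mu_i\|_2^2+\|\mu_j\|_2^2\big)=\EE\|\mu_1\|_2^2\leq q_{n+1}+2^{-(n+1)}. \]
The last term accounts for the event that two independent uniform elements of $A_{n+1}$ coincide. Thus $q_n\leq q_{n+1}+2^{-(n+1)}$, and summing gives \eqref{half}.

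{\em The subgroup $H$ is not a measure free factor.} Suppose it is, and let $\T$ be the random tree. Let $Z_n\subset G$ be the set of first edges of the paths from $xH$ to $xaH$, for $x\in G$ and $1\neq a\in A_n$. For each such $a$, let $x$ send a unit of mass to that edge. Since $H_n$ commutes with $A_n$, the path depends only on $a$ and $xH_n$. So every element of $Z_n$ receives at least $|H_n|$. By invariance, the expected mass received at $1$ equals the expected mass sent from $1$. As $|H_n|\geq|C_{n-1}|=|A_n|^{2^{n-1}-1}$, we obtain
\[ \PP(1\in Z_n)\leq|A_n|/|H_n|\longrightarrow0. \]

Partition $G/H$ according to the components of $\T$ with the edges in $Z_n$ removed. This partition has $q_n=0$. On the other hand, the path in $\T$ between the two cosets $iH$, $i\in A_1$, is finite, so it avoids $Z_n$ with probability tending to $1$. For large $n$ we get $q_1>1/2$, contradicting \eqref{half}.

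{\em The finitely generated example.} Embed $H$ in a finitely generated group $\Lambda$, and let $G'=G*_H\Lambda$. Since $A_{n+1}\subset\langle A_n,H\rangle$ for all $n$, the group $G'$ is generated by $A_1$ and $\Lambda$. We have $G'=G_{\leq n}*_{K_{n+1}}(G_{>n}*_H\Lambda)$, and the normal form in $G*_H\Lambda$ shows that $\bigcap_n(G_{>n}*_H\Lambda)=\Lambda$. So $\Lambda$ is $L^2$-closed, as before. The proof that $H$ is not a measure free factor used only that it contains every $C_n$ and meets every $A_n$ trivially. It therefore applies to $\Lambda\leq G'$ as well.
\end{proof}

\end{document}
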